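\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\va}{\boldsymbol{a}}
\newcommand{\vc}{\boldsymbol{c}}
\newcommand{\vx}{\boldsymbol{x}}
\newcommand{\vy}{\boldsymbol{y}}
\newcommand{\vw}{\boldsymbol{w}}
\newcommand{\vg}{\boldsymbol{g}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\eps}{\epsilon}
\newcommand{\beps}{\bar{\epsilon}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\QC}{\mathrm{QC}}
\newcommand{\ANE}{\mathbf{ANE}}
\newcommand{\WSNE}{\mathbf{WSNE}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dist}{dist}

\title{The Exact Query Exponent of Approximate\\ Nash Equilibria in Large Games}
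\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent of the randomized query complexity of approximate Nash equilibria (ANE) in binary-action, $n$-player games. For every constant $\eps\in(0,1/2)$, finding an $\eps$-ANE takes $2^{(1-H(\eps))n\pm o(n)}$ payoff queries, where $H$ is the binary entropy function. The best previous bounds were Rubinstein's $2^{\Omega(n)}$, for some small constant $\eps$, and the trivial $2^n$. For well-supported Nash equilibria (WSNE) the answer is $2^{n-o(n)}$ for every constant $\eps<1$, so the two notions are exponentially separated.

With $\alpha$ actions per player, we determine the exponent for every $\eps<1/2$, and we prove a $2^{\Omega(n)}$ lower bound for every $\eps<1-1/\alpha$, the point at which uniform play becomes a solution. The sharp lower bounds come from games that store an End-of-Line vertex in a capacity-achieving code and move it with a small two-dimensional clock.
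\end{abstract}

\section{Introduction}\label{sec:intro}

Every finite game has a Nash equilibrium \cite{Nash}, but a game with $n$ players and $\alpha$ actions per player has $\alpha^n$ pure strategy profiles. It is natural to ask how much of this table must be inspected to find an equilibrium, even an approximate one.

We study this question in the payoff query model. Payoffs lie in $[0,1]$. An algorithm with unlimited computational power adaptively chooses pure strategy profiles, and learns the payoffs of all players at each of them. It must output an $\eps$-\emph{approximate Nash equilibrium} (ANE), a mixed strategy profile from which no player gains more than $\eps$ by deviating. We also consider $\eps$-\emph{well-supported Nash equilibria} (WSNE), in which every action played with positive probability is within $\eps$ of a best response. Precise definitions are in Section~\ref{sec:prelim}. Note that $\alpha^n$ queries always suffice, and that uniform play is an $\eps$-ANE once $\eps\ge 1-1/\alpha$.

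\subsubsection*{Prior Results and Related Work}

Hart and Nisan \cite{HN} showed that deterministic algorithms need exponentially many queries even for approximate correlated equilibria. For randomized algorithms and binary-action games, Babichenko \cite{Bab} proved a $2^{\Omega(n)}$ lower bound for $\eps$-WSNE. Chen, Cheng and Tang \cite{CCT} reduced WSNE to ANE and obtained $2^{\Omega(n/\log n)}$ for $\eps$-ANE. Rubinstein \cite{Rub} improved this to $2^{\Omega(n)}$, even when a small fraction of the players may be far from best responding, and Babichenko and Rubinstein \cite{BR} extended his bound to communication complexity. In these lower bounds for Nash equilibria, both $\eps$ and the constant in the exponent are small and unspecified. To our knowledge they remain the best known for large games. For two players with $N$ actions each, G\"o\"os and Rubinstein \cite{GR} obtained the nearly optimal bound $N^{2-o(1)}$, again for a small constant $\eps$.

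Large values of $\eps$ have been studied from the computational side. Deligkas, Fearnley, Hollender and Melissourgos \cite{DFHM} proved that, in binary-action graphical games, $\eps$-ANE is PPAD-hard for every constant $\eps<1/2$ and $\eps$-WSNE for every constant $\eps<1$. Recently Deng, Li, Wang and Zhang \cite{DLWZ} amplified the hardness of ANE to every constant $\eps<1$ in games with constantly many players and large action sets.

\subsubsection*{Our Results}

Following \cite{CCT}, let $\QC_p(\ANE_\alpha(n,\eps))$ be the least number of queries with which a randomized algorithm finds an $\eps$-ANE with probability at least $p$ in every $\alpha$-action, $n$-player game. Define $\QC_p(\WSNE_\alpha(n,\eps))$ likewise. We omit $p$ when $p=2/3$. Logarithms are to base $2$, and $H(\eps)=-\eps\log\eps-(1-\eps)\log(1-\eps)$.

\begin{theorem}[Main]\label{thm:main}
For every constant $\eps\in(0,1/2)$,
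\[
\QC(\ANE_2(n,\eps))=2^{(1-H(\eps))n\pm O(n^{2/3}\log^{1/3}n)}.
\]
Moreover, $\QC_p(\ANE_2(n,\eps))\ge p\cdot 2^{(1-H(\eps))n-O(n^{2/3}\log^{1/3}n)}-1$ for every $p\in(0,1]$.
\end{theorem}

Thus the exponent is the capacity of the binary symmetric channel with error probability $\eps$. The algorithm that attains it is nonadaptive. The same formula holds when $\eps$ varies with $n$, all the way to the polynomial regime.

\begin{theorem}\label{thm:range}
Let $\eps=\eps(n)\in[0,1/2]$ and $E=(1-H(\eps))n$. If $E/\log n\to\infty$, then $\QC(\ANE_2(n,\eps))=2^{(1\pm o(1))E}$. Polynomially many queries suffice if and only if $\eps\ge 1/2-O(\sqrt{(\log n)/n})$.
\end{theorem}

For more actions the relevant quantity is
\[
I_\alpha(\eps)=\log\alpha-H(\eps)-\eps\log(\alpha-1).
\]

\begin{theorem}\label{thm:actions}
Let $\alpha\ge3$ and $\eps\in(0,1-1/\alpha)$ be constants.
\begin{enumerate}
\item If $\eps<1/2$, then $\QC(\ANE_\alpha(n,\eps))=2^{I_\alpha(\eps)n\pm O(n^{2/3}\log^{1/3}n)}$.
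\item In all cases $\QC(\ANE_\alpha(n,\eps))\le 2^{I_\alpha(\eps)n+o(n)}$, and there is a constant $c>0$ such that $\QC_p(\ANE_\alpha(n,\eps))=2^{\Omega(n)}$ for $p=2^{-cn}$.
\end{enumerate}
\end{theorem}

So every constant error that beats uniform play costs exponentially many queries. We do not determine the constant in the exponent when $\alpha\ge 3$ and $1/2\le\eps<1-1/\alpha$.

\subsubsection*{Approximate vs Well-Supported Nash Equilibria}

For WSNE, approximation does not lower the exponent at all.

\begin{theorem}\label{thm:wsne}
For all constants $\alpha\ge2$ and $\eps\in[0,1)$, and every $p\in(0,1]$,
\[
\QC_p(\WSNE_\alpha(n,\eps))\ge p\cdot\alpha^{\,n-O(n^{2/3}\log^{4/3}n)}-1.
\]
\end{theorem}

An ANE can be converted into a WSNE of the same game with few queries, at the price of a loss in accuracy that grows with $n$ \cite{DGP,Bab}. Chen, Cheng and Tang \cite{CCT} pointed out that no conversion with constant loss was known, and worked around this by enlarging the game. Our bounds show that no such conversion exists.

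\begin{corollary}\label{cor:convert}
Let $\eps'\in(0,1/2)$ and $\eps\in[0,1)$ be constants. Any procedure that is given an $\eps'$-ANE of a binary-action game, and finds an $\eps$-WSNE of that game with probability at least $2/3$, needs $2^{n-o(n)}$ queries.
\end{corollary}

\subsubsection*{Our Approach}

In an $\eps$-ANE each player may make a mistake with probability $\eps$. An algorithm can therefore add $\eps$-noise to every strategy. Each noisy pure profile is spread over about $2^{H(\eps)n}$ entries of the table, so a random sample of about $2^{(1-H(\eps))n}$ entries estimates all the noisy payoffs at once.

For the lower bound we regard the same mistakes as a noisy channel. As in earlier work, we hide the end of a long directed path. To match the upper bound, the game must hold a single copy of the current vertex, encoded at a rate close to capacity. We split the vertex into many \emph{registers}, each stored by its own block of players, and rewrite only a few registers at a time.

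The difficulty is to exclude equilibria in which registers hold garbage or are caught between two codewords. For this we use a \emph{clock}, a point in the plane controlled by $o(n)$ players. The clock turns forward when the registers clearly spell a point of the path, and backward when they do not. It can stand still only when they spell such a point faintly. In that case the registers are told to play that very point, which makes it clear, a contradiction. The argument fails only at the end of the path.

When $\eps\ge1/2$, a block can play an equal mixture of two codewords, and unique decoding is impossible. Here we combine list decoding with the multi-round filtering of Deng, Li, Wang and Zhang \cite{DLWZ}, losing a constant factor in the exponent.

Several other ingredients have precedents. The forward and backward layers around a path go back to Hirsch, Papadimitriou and Vavasis \cite{HPV}. Error-correcting codes were brought into this construction by Rubinstein \cite{Rub}, and G\"o\"os and Rubinstein \cite{GR} route End-of-Line through a network with local moves. Groups of players and concentration are used to absorb mistakes in \cite{CCT,DFHM}. Our coding lemma is a form of the coding theorem for arbitrarily varying channels \cite{AW,CK}, and its passage from list decoding to unique decoding is in the spirit of \cite{PSW}. On the algorithmic side, smoothing by noise was used for anonymous games in \cite{GT}, and uniform sampling for smooth equilibria in \cite{DGHS}. Our proofs use only Nash's theorem and standard inequalities.

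\subsubsection*{Organization}

Section~\ref{sec:prelim} contains definitions, and Section~\ref{sec:alg} the algorithm. Section~\ref{sec:rule} constructs a hard fixed-point problem. We reduce it to equilibria with $\eps<1/2$ in Section~\ref{sec:reduc}, and with any $\eps<1-1/\alpha$ in Section~\ref{sec:filter}. The theorems are derived in Section~\ref{sec:proofs}, and Section~\ref{sec:conclude} lists open problems.

\section{Preliminaries}\label{sec:prelim}

A game has players $[n]=\{1,\dots,n\}$, actions $[\alpha]$, and payoff functions $u_i:[\alpha]^n\to[0,1]$. In a mixed strategy profile $\vx$, player $i$ plays action $k$ with probability $x_{i,k}$, independently of the others. We write $u_i(\vx)$ for her expected payoff, and $u_i(k,\vx_{-i})$ for her expected payoff when she switches to $k$. Throughout, $\alpha$ is fixed and implicit constants may depend on it.

\begin{definition}
A profile $\vx$ is an \emph{$\eps$-ANE} if $u_i(\vx)\ge u_i(k',\vx_{-i})-\eps$ for all $i$ and $k'$. It is an \emph{$\eps$-WSNE} if $u_i(k,\vx_{-i})\ge u_i(k',\vx_{-i})-\eps$ for all $i$, $k'$ and $k$ with $x_{i,k}>0$.
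\end{definition}

All our hard games have the following form.

\begin{definition}
In a \emph{target game}, each player $i$ has a \emph{target} $\tau_i(\va_{-i})\in[\alpha]$. She receives $1$ if $a_i=\tau_i(\va_{-i})$ and $0$ otherwise. Under a profile $\vx$, she is \emph{locked} to $k$ if $\Pr_{\va\sim\vx}[\tau_i(\va_{-i})=k]\ge1-1/n$. The profile is \emph{$\eps$-obedient} if $x_{i,k}\ge1-\eps-4/n$ whenever $i$ is locked to $k$.
\end{definition}

A group of players is locked to a string of actions if each member is locked to her entry of the string. For $n>2$ there is at most one such string.

\begin{lemma}\label{lem:obey}
In a target game with $n\ge4$, every $\eps$-ANE with $\eps\le 1$ is $\eps$-obedient, and every $\eps$-WSNE with $\eps<1-2/n$ is $0$-obedient.
\end{lemma}
\begin{proof}
If $i$ is locked to $k$, then $k$ is better than every other action by at least $1-2/n$. In the WSNE case this forces $x_{i,k}=1$. In the ANE case it gives $1-x_{i,k}\le\eps/(1-2/n)\le\eps+4/n$.
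\end{proof}

We write $d(\cdot,\cdot)$ for Hamming distance and $\clip(t)=\min\{1,\max\{0,t\}\}$. On $[0,1-1/\alpha]$ the function $I_\alpha$ is convex and decreasing, and
\begin{equation}\label{eq:I}
-I_\alpha'(\eps)=\log\frac{(\alpha-1)(1-\eps)}{\eps},\qquad I_\alpha(\eps)\ge2\,(1-1/\alpha-\eps)^2,
\end{equation}
the latter by Pinsker's inequality. For $\eps$ in this interval, a Hamming ball of radius $\eps b$ contains at most a $2^{-bI_\alpha(\eps)}$ fraction of $[\alpha]^b$.

We use McDiarmid's inequality \cite{McD}. If $f$ is a function of $b$ independent variables, and changing one variable changes $f$ by at most $\Delta$, then each of the events $f\ge\Ex f+t$ and $f\le \Ex f-t$ has probability at most $\exp(-2t^2/(b\Delta^2))$. We also need a vector version that does not depend on the dimension.

\begin{lemma}\label{lem:conc}
Suppose that changing one argument of $\Phi:[\alpha]^b\to\mathbb{R}^D$ changes its value by at most $\Delta$ in $\ell_1$-norm. If $\va,\va'$ are independent samples from the same product distribution, then
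\[
\Pr\big[\|\Phi(\va)-\Phi(\va')\|_\infty>t\big]\le4\exp\big(-t^2/(b\Delta^2)\big).
\]
\end{lemma}
\begin{proof}
For each $\vxi\in\{\pm1\}^D$, the variable $\langle\vxi,\Phi(\va)-\Phi(\va')\rangle$ has mean zero and depends on $2b$ independent variables. Its absolute value exceeds $t$ with probability at most $2\exp(-t^2/(b\Delta^2))$. On the other hand, for any fixed vector $\vw$ and uniformly random $\vxi$, we have $|\langle\vxi,\vw\rangle|\ge\|\vw\|_\infty$ with probability at least $1/2$. To see this, condition on all signs except that of a largest entry.
\end{proof}

\section{An Algorithm that Samples the Payoff Table}\label{sec:alg}

\begin{proposition}\label{prop:upper}
Let $n\ge2$, $0\le\eps<1-1/\alpha$ and $E=nI_\alpha(\eps)$. A nonadaptive algorithm finds an $\eps$-ANE with probability at least $2/3$ using $2^{E+O(\sqrt{E\log n}+\log n)}$ queries.
\end{proposition}
\begin{proof}
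If $\eps\le2/n$, then $E=n\log\alpha-O(\log n)$ and we query everything. Otherwise let $\eps_0=\eps-1/n$ and $E_0=nI_\alpha(\eps_0)$. By \eqref{eq:I}, $E_0\le E+O(\log n)$.

To \emph{add noise} to an action is to replace it, with probability $\eps_0$, by a uniformly random different action. For $\vc\in[\alpha]^n$, let $\pi_{\vc}$ be the distribution obtained by adding noise to each coordinate independently, and let $\tilde u_i(\vc)=\Ex_{\va\sim\pi_{\vc}}[u_i(\va)]$. We have
\[
\alpha^n\pi_{\vc}(\va)=2^{E_0}\,\theta^{\,\eps_0n-d(\va,\vc)},\qquad\text{where }\theta=(\alpha-1)(1-\eps_0)/\eps_0>1.
\]
Let $t=\sqrt{2\eps_0n\ln(4n)}$. By the Chernoff bound, the event $d(\va,\vc)<\eps_0n-t$ has probability at most $1/(4n)$ under $\pi_{\vc}$. Outside this event, $\alpha^n\pi_{\vc}(\va)\le L:=2^{E_0}\theta^t$.

We have $\sqrt{\eps_0}\log\theta=O(\sqrt{I_\alpha(\eps_0)})$. Indeed, the left side is bounded, and it is $O(1-1/\alpha-\eps_0)$ near $1-1/\alpha$, so \eqref{eq:I} applies. Hence $\log L=E_0+O(\sqrt{E_0\log n})$.

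Query $q$ independent uniformly random profiles $\va$, and let $\hat u_i(\vc)$ be the average over them of
\[
\alpha^n\pi_{\vc}(\va)\,u_i(\va)\cdot\mathbf{1}[d(\va,\vc)\ge\eps_0n-t].
\]
This variable lies in $[0,L]$. Its mean is at most $1$ and is within $1/(4n)$ of $\tilde u_i(\vc)$, and its variance is at most $L$. By Bernstein's inequality and a union bound over the $n\alpha^n$ pairs $(i,\vc)$, with $q=O(Ln^3)$ we get $|\hat u_i(\vc)-\tilde u_i(\vc)|\le1/(2n)$ for all of them with probability at least $2/3$.

Take an exact equilibrium $\vxi$ of the game with payoffs $\hat u_i$, and output the profile $\vx$ obtained by adding noise to $\vxi$. For all $i$ and $k$,
\[
u_i(\vx)=\tilde u_i(\vxi)\ge\tilde u_i(k,\vxi_{-i})-1/n\ge(1-\eps_0)\,u_i(k,\vx_{-i})-1/n\ge u_i(k,\vx_{-i})-\eps.\qedhere
\]
\end{proof}

\section{A Hard Fixed-Point Problem}\label{sec:rule}

In this section $K\ge2$ is even, $\Gamma$ is an alphabet of size $m\ge\max\{8,K\}$, and $N=m^K$. Implicit constants are absolute.

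\subsection{The hidden sink}

The \emph{vertices} are the strings in $\Gamma^K$. Fix one of them, $o$, as the \emph{source}. A permutation $\sigma$ of $\Gamma^K$ defines the \emph{arcs} $(v,\sigma(v))$ with $\sigma(v)\ne o$, and the \emph{sink} $v^*=\sigma^{-1}(o)$.

For $j\in[K]$, the \emph{$j$-key} of a pair of vertices $(v,w)$ is
\[
(w_1,\dots,w_{j-1},v_{j+1},\dots,v_K).
\]
A \emph{$j$-cell} is the set of all pairs with a given $j$-key. It is a product of two sets of vertices and contains $Nm$ pairs. A \emph{cell query} names a cell and returns the arcs in it. The arc out of a given vertex can be found with one query to a $1$-cell, and the arc into it with one query to a $K$-cell. Call $\sigma$ \emph{good} if $v^*\ne o$ and every cell contains fewer than $m^2$ arcs.

\begin{lemma}\label{lem:search}
A uniformly random $\sigma$ is good with probability at least $1/2$. For any algorithm that makes at most $q$ cell queries, the probability that $\sigma$ is good and the algorithm outputs $v^*$ is at most $8(q+1)m^{2-K}$.
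\end{lemma}
\begin{proof}
A cell $X\times Y$ contains $t=m^2$ or more arcs with probability at most
\[
\binom{|X|}{t}\Big(\frac{|Y|}{N}\Big)^t\le \frac{m^t}{t!}\le\Big(\frac em\Big)^{m^2}\le m^{-m^2/2}.
\]
There are $Km^{K-1}\le m^K$ cells, and $\Pr[v^*=o]=1/N$. This gives the first claim.

For the second, we may assume that the algorithm is deterministic, that $qm^2\le N/4$, and that it aborts on receiving $m^2$ or more arcs in one answer. Call a vertex $v$ \emph{heavy} once more than $N/4$ of the pairs $(v,\cdot)$ lie in queried cells, and \emph{light} until then. At most $4qm$ vertices ever become heavy.

Condition on a sequence of answers that has not caused an abort, and let $v$ be light at that point. We claim that $v=v^*$ with conditional probability at most $2/N$. Let $\sigma$ be consistent with the answers and satisfy $\sigma(v)=o$. For each vertex $w$, let $\sigma_w$ be obtained by exchanging the values of $\sigma$ at $v$ and $w$. For $w\neq v$, this deletes the arc $(w,\sigma(w))$ and adds the arc $(v,\sigma(w))$. The first of these lies in a queried cell for at most $qm^2\le N/4$ choices of $w$, and the second for at most $N/4$ choices. So $\sigma_w$ is consistent with the answers for at least $N/2$ choices of $w$. The map $(\sigma,w)\mapsto\sigma_w$ is injective, because $w=\sigma_w^{-1}(o)$. The claim follows.

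Say that the algorithm \emph{guesses} $v$ when it chooses a query that makes $v$ heavy, or outputs $v$ while it is light. There are at most $4qm+1$ guesses. Each is determined by the preceding answers, and so is correct with conditional probability at most $2/N$. The output is always among the guesses. Hence it is correct with probability at most $(8qm+2)/N$.
\end{proof}

\subsection{Labels and steps}

Let $\sigma$ be good. We subdivide the arcs so that only a few symbols change at a time.

Order the pairs of vertices lexicographically. The \emph{tag} $t_j(e)$ of an arc $e$ is its rank among the arcs in its $j$-cell. We write tags as elements of $\Gamma^2$, and reserve one element as a blank. A \emph{label} is a string in $\Gamma^{K+4}$, whose positions are called \emph{registers}. It consists of $K$ data registers, an odd tag slot and an even tag slot, each slot having two registers.

The label $\ell(v)$ of a vertex has data $v$. Its odd slot holds $t_1$ of the arc out of $v$, and its even slot holds $t_K$ of the arc into $v$. A slot is blank if the arc does not exist. For an arc $e=(v,w)$, let $\ell_0(e)=\ell(v)$ and $\ell_K(e)=\ell(w)$. For $0<j<K$, let $\ell_j(e)$ have data
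\[
(w_1,\dots,w_j,v_{j+1},\dots,v_K)
\]
and tags $t_j(e)$ and $t_{j+1}(e)$, each in the slot given by the parity of its index.

A \emph{step} is a pair $f=(f^-,f^+)$ of labels, its \emph{tail} and \emph{head}. Steps come in $K+1$ \emph{phases}.
\begin{itemize}
\item The steps of phase $0$ are the \emph{loops} $(\ell(v),\ell(v))$. The \emph{core} of this phase is the set of all registers.
\item For $j\in[K]$, the steps of phase $j$ are the pairs $(\ell_{j-1}(e),\ell_j(e))$. The core consists of the data registers other than the $j$th, together with the slot of the parity of $j$.
\end{itemize}
The loops at $o$ and $v^*$ are the \emph{source loop} and the \emph{sink loop}. All other steps are \emph{ordinary}. On the core of phase $j\ge1$, both ends of a step spell the $j$-key of $e$ and the tag $t_j(e)$, and these determine $e$. We therefore have the following properties.
\begin{enumerate}
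\item[(P1)] The two ends of a step agree on the core of its phase. Distinct steps of the same phase differ on the core.
\item[(P2)] The heads of phase $j$ are exactly the tails of phase $j+1$ (mod $K+1$), with two exceptions. The head of the sink loop is not a tail of phase $1$, and the tail of the source loop is not a head of phase $K$.
\item[(P3)] Given a phase and a string on its core, three cell queries find the step that matches the string, or show that there is none.
\end{enumerate}
In (P3), for $j\ge1$ one query finds $e$ and two more find the remaining tags. For $j=0$, two queries find $\ell(v)$.

\subsection{States and the rule}

A \emph{state} is a pair $z=(\vy,\mu)$. The \emph{clock} $\vy$ is a point of $[-2,2]^2$. For each register $k$ and symbol $s\in\Gamma$ there is a \emph{strength} $\mu_{k,s}\in[0,1]$, and for each $k$ at most one strength is positive. The distance between states is
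\[
\|z-z'\|=\max\big\{K\|\vy-\vy'\|_\infty,\ \|\mu-\mu'\|_\infty\big\}.
\]
For a label $\ell$, let $W(\ell)=\min_k\mu_{k,\ell_k}$. For a step $f$, let $W(f)$ be the same minimum for either end of $f$, taken only over the core. Thus $W(f)\ge W(f^-),W(f^+)$. Call $f$ \emph{active} if $W(f)>0$. By (P1), each phase has at most one active step.

Let $(r,\theta)$ be the polar coordinates of $\vy$. Assign the angles in $[-\pi/2,\pi/2)$ to phase $0$. Divide $[\pi/2,3\pi/2)$ into $K$ equal half-open intervals and assign them, in order, to phases $1,\dots,K$. For $\vy\ne0$, the \emph{current phase} is the one containing $\theta$, and $\phi\in[0,1)$ is the relative position of $\theta$ in its interval.

For an ordinary step $f$, let $V_f$ be the function of $\phi$ that takes the values $W(f^-)$, $W(f)$, $W(f^+)$ at $\phi=0,\frac12,1$ and is linear in between. For the source loop let $V_f=\phi\,W(f)$, and for the sink loop let $V_f=(1-\phi)W(f)$. In all cases $0\le V_f\le W(f)$. The \emph{validity} of $z$ is
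\[
V(z)=\max\{V_f: f\text{ is a step of the current phase}\}.
\]
By (P2), $V$ is continuous where one phase meets the next. It is $1$-Lipschitz in $\mu$ and $2$-Lipschitz in $\phi$. Each phase has angular length at least $\pi/K$, so $V$ is $O(1)$-Lipschitz on the states with $r\ge1/2$.

Let $S$ be the segment from $(0,0)$ to $(1,0)$, and let $\dist$ denote Euclidean distance. Put
\[
\beta=\clip(4r-2)\,(2V-1),\qquad \omega=W(\ell(o)),\qquad\psi=\clip\big(1-4\dist(\vy,S)\big),
\]
with $\beta=0$ at $\vy=0$. Define the vector field
\begin{equation}\label{eq:field}
\vg(z)=(1-r)\,(y_1,y_2)+\beta\,(-y_2,y_1)-\omega\psi\,(1,0).
\end{equation}
It is $O(1)$-Lipschitz on all states. The first term pulls the clock to the unit circle, and the second turns it forward or backward. The third removes the rest points that the origin and the source would otherwise create.

The \emph{rule} $\calR_\sigma$ maps a state to one \emph{command} for each of its $K+6$ \emph{components}, namely the two clock coordinates and the $K+4$ registers.
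\begin{itemize}
\item The command for clock coordinate $i$ is $+$ if $g_i(z)\ge0$, and $-$ otherwise.
\item The commands for the registers form a label. If $r\ge1/2$ and the current phase has an active step $f$, this label is $f^-$ when $\phi<1/2$ and $f^+$ when $\phi\ge1/2$. In all other cases it is $\ell(o)$.
\end{itemize}
By (P3), five cell queries evaluate the rule at any state: three find the active step and two find $\ell(o)$.

\begin{definition}
A state \emph{obeys} the command $\pm$ for clock coordinate $i$ if $y_i=\pm2$. It obeys the command $s$ for register $k$ if $\mu_{k,s}=1$. A state $z$ is \emph{$\eta$-stable} if, for every component whose command is the same at all states within distance $\eta$ of $z$, the state $z$ obeys that command.
\end{definition}

\begin{lemma}\label{lem:stable}
There is an absolute constant $\eta\in(0,1)$ such that, for every good $\sigma$, every $\eta$-stable state has $W(\ell(v^*))>0$. In particular, the symbols of positive strength in its data registers spell $v^*$.
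\end{lemma}
\begin{proof}
Let $\eta$ be sufficiently small, let $z$ be $\eta$-stable, and let $\mathcal B$ be the ball of radius $\eta$ around $z$. Unless stated otherwise, all quantities are evaluated at $z$.

\medskip\noindent\emph{Step 1: $|\vg|=O(\eta)$.}
For each $i$, either $|g_i|=O(\eta)$, or $g_i$ has a constant sign on $\mathcal B$ and then $y_i=2\,\mathrm{sign}(g_i)$. Hence $\langle\vg,\vy\rangle\ge-O(\eta)$. If the second alternative held for some $i$, then $r\ge2$ and $\psi=0$. This would give $\langle\vg,\vy\rangle=(1-r)r^2\le-4$, a contradiction.

\medskip\noindent\emph{Step 2: we cannot have both $\omega=1$ and $\vy\in Q$, where $Q=\{\vy:\dist(\vy,S)\le1/4\}$.}
Suppose that both hold. A point of $Q$ with $r\ge1/2$ has $y_1>0$. For such a point the current phase is $0$, the source loop is active, and $2V-1=2\phi-1=2\theta/\pi$. So $\vg=\vg^\circ(\vy)$, where $\vg^\circ$ is given by \eqref{eq:field} with $\omega=1$ and $\beta=\clip(4r-2)\cdot2\theta/\pi$.

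The function $\vg^\circ$ is continuous on the compact set $Q$ and depends on no parameter. To contradict Step 1, it suffices to show that it has no zero. Its coordinates are
\[
g_1^\circ=(1-r)y_1-\beta y_2-\psi,\qquad g_2^\circ=(1-r)y_2+\beta y_1.
\]
On $Q$ we have $\beta y_2\ge0$, and $\beta=0$ unless $y_1>0$. There are three cases.
\begin{itemize}
\item If $y_2\ne0$ and $r<1$, then $y_2\,g_2^\circ>0$.
\item If $y_2\ne0$ and $r\ge1$, then $y_1>0$ and $\beta y_2>0$, so $g_1^\circ<0$.
\item If $y_2=0$, then $g_1^\circ=(1-|y_1|)y_1-\psi$. On $S$ this is at most $\frac14-1$. For $-\frac14\le y_1<0$ and for $y_1>1$, its first term is negative.
\end{itemize}

\noindent\emph{Step 3: $r=1\pm O(\eta)$ and $V=\frac12\pm O(\eta)$.}
Suppose that $\psi>0$ and $\omega>\eta$. Then the source loop is active throughout $\mathcal B$, and every state of $\mathcal B$ has $r<1/2$ or $y_1>0$. So the commanded label is $\ell(o)$ throughout $\mathcal B$. Stability gives $\omega=1$, contradicting Step 2. Thus $\omega\psi\le\eta$, and Step 1 yields
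\[
r\sqrt{(1-r)^2+\beta^2}=O(\eta).
\]
If $r\le1/4$, the commanded label is again $\ell(o)$ throughout $\mathcal B$. Then $\omega=1$ and $\vy\in Q$, contradicting Step 2. So $r>1/4$, and both $1-r$ and $\beta$ are $O(\eta)$. This proves the claim.

\medskip\noindent\emph{Step 4: the sink loop is active.}
By Step 3 the current phase has an active step $f$, with $W(f)\ge V>\eta$. This step is active throughout $\mathcal B$. Also $r>1/2$ throughout $\mathcal B$, and the angle varies there by only $O(\eta/K)$. Assume that $f$ is not the sink loop. We show that
\begin{equation}\label{eq:clear}
W(f)=1,\quad\text{and}\quad V\ge4/5\ \text{ if $f$ is ordinary}.
\end{equation}

If $|\phi-\frac12|\le\frac1{10}$, the commanded label is $f^-$ or $f^+$ throughout $\mathcal B$. These agree on the core, so stability gives $W(f)=1$. If $f$ is ordinary, then $V\ge(1-2|\phi-\frac12|)W(f)\ge4/5$.

Otherwise, let $\ell$ be the end of $f$ that is commanded at $z$. We claim that $\ell$ is commanded throughout $\mathcal B$. This is clear if $\mathcal B$ stays in the current phase. If it does not, then $\phi$ is within $O(\eta)$ of $0$ or $1$, so $W(\ell)\ge V-O(\eta)>\eta$. The case in which $f$ is the source loop and $\phi=O(\eta)$ cannot occur, since there $V\le\phi$. By (P2), $\ell$ is therefore also the adjoining end of a step $f'$ of the neighboring phase. Since $W(f')\ge W(\ell)>\eta$, the step $f'$ is active throughout $\mathcal B$. The part of $\mathcal B$ in that phase lies in its adjoining half, where $\ell$ is commanded. This proves the claim. Stability now gives $W(\ell)=W(f)=1$, and so $V=1$ if $f$ is ordinary. This establishes \eqref{eq:clear}.

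By \eqref{eq:clear} and Step 3, $f$ is not ordinary. So it is the source loop, with $\omega=1$ and $\phi=V=\frac12\pm O(\eta)$. Then $\vy$ is within $O(\eta)$ of $(1,0)$, contradicting Step 2. Hence $f$ is the sink loop, and $W(\ell(v^*))=W(f)>0$.
\end{proof}

From now on $\eta$ is this constant, and \emph{stable} means $\eta$-stable.

\section{A Reduction from Stable States to Equilibria}\label{sec:reduc}

This section proves the sharp lower bound, in a form that is uniform in $\eps$.

\begin{proposition}\label{prop:lower}
There is a constant $C=C(\alpha)$ with the following property. Let $n\ge4$ and $0<\eps<1/2$, and put
\[
E=nI_\alpha(\eps),\qquad\gamma=1/2-\eps,\qquad\kappa=(\gamma^2n/\ln n)^{1/3}.
\]
If an algorithm with $q$ payoff queries finds an $\eps$-obedient profile with probability at least $p$ in every $\alpha$-action, $n$-player target game, then
\[
p\le(q+1)\,2^{-E\,(1-C\log(1/\eps)/\kappa)}.
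\]
\end{proposition}

\subsection{Parameters}

We first choose a large constant $A=A(\alpha)$, and then a much larger $C$. Implicit constants may depend on $A$ but not on $C$. We may assume $\kappa\ge C\log(1/\eps)\ge C$, since otherwise the bound is trivial. Let $K$ be an even integer in $[\kappa,\kappa+2]$, and set
\[
h=\Big\lceil\frac{A^2K^2\ln n}{\gamma^2}\Big\rceil,\qquad b=\Big\lfloor\frac{n-2h}{K+4}\Big\rfloor,\qquad M=A\sqrt{b\ln n},
\]
\[
\beps=\eps+4/n,\qquad R=\beps b+8M,\qquad m=\big\lfloor2^{\,bI_\alpha(R/b)}/8\big\rfloor.
\]
Since $(\ln n)/n=\gamma^2/\kappa^3$, we have $h=O(n/\kappa)$ and $b=(1-O(1/\kappa))\,n/K$. Both $M/b$ and $4/n$ are $O(\gamma/\kappa)$. In particular,
\[
\beps\le\tfrac12-\tfrac\gamma2,\qquad16M\le\gamma b,\qquad R\le b/2,\qquad R/b=\eps+O(\gamma/\kappa).
\]
We also have $\gamma R\ge2M$. Use $R\ge8M$ if $\gamma\ge1/4$, and $R\ge b/4$ otherwise.

Next, \eqref{eq:I} gives $\gamma\,|I'_\alpha(\eps)|=O(I_\alpha(\eps)\log(1/\eps))$. Indeed, for $\alpha=2$ we have $|I_2'(\eps)|=O(\gamma\log(1/\eps))$ and $I_2(\eps)\ge2\gamma^2$, while for $\alpha\ge3$ the value $I_\alpha(\eps)$ is bounded away from zero. Convexity now gives $I_\alpha(R/b)\ge I_\alpha(\eps)(1-O(\log(1/\eps)/\kappa))$. As $E/K=\Omega(\kappa^2\ln n)$, we conclude that
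\begin{equation}\label{eq:rate}
K\log m\ge E\,\big(1-O(\log(1/\eps)/\kappa)\big)\qquad\text{and}\qquad m\ge\max\{n,K,160\}.
\end{equation}
Let $\Gamma$ be an alphabet of size $m$.

\subsection{The code}

The mistakes in an equilibrium may depend on the codeword being played. We therefore need a code that withstands every product distribution with small enough error probabilities.

\begin{lemma}\label{lem:code}
There are words $\vc_s\in[\alpha]^b$, $s\in\Gamma$, with the following property. Let $s\in\Gamma$, and let $\va\in[\alpha]^b$ have independent coordinates, each of which agrees with $\vc_s$ with probability at least $1-\beps$. Then, with probability at least $1-n^{-2}$,
\[
d(\va,\vc_{s'})\ge d(\va,\vc_s)+M\qquad\text{for all }s'\ne s.
\]
\end{lemma}
\begin{proof}
Choose $2m$ words independently and uniformly. A ball of radius $R$ has measure at most $1/(8m)$. So the expected number of pairs at distance at most $R$ is at most $m/4$, and there are more than $m$ such pairs with probability at most $1/4$. Let $\Lambda=\lceil b\log\alpha\rceil$. Some ball of radius $R$ contains $\Lambda$ of the words with probability at most $\alpha^b4^{-\Lambda}\le1/2$. Fix a choice for which neither event occurs, delete one word from each close pair, and keep $m$ words. They have pairwise distances greater than $R$, and every ball of radius $R$ contains fewer than $\Lambda$ of them.

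Let $\delta=\exp(-M^2/(2b))=n^{-A^2/2}$. Then $\Pr[d(\va,\vc_s)>\beps b+M]\le\delta$. For $s'\ne s$, let $\mathcal{F}_{s'}$ be the event that
\[
d(\va,\vc_s)\le\beps b+M\quad\text{and}\quad d(\va,\vc_{s'})-d(\va,\vc_s)<M.
\]
The last difference is a sum of more than $R$ independent terms in $[-1,1]$, each with mean at least $1-2\beps\ge\gamma$. Its mean is at least $\gamma R\ge2M$, so $\Pr[\mathcal{F}_{s'}]\le\delta$.

Suppose that the union of these events has probability greater than $2\Lambda\delta$. Go through the symbols $s'$ in order and collect them into classes, closing a class as soon as the probability newly covered by its events exceeds $\delta$. Each class newly covers at most $2\delta$, so at least $\Lambda$ disjoint classes are closed.

For each of the first $\Lambda$ classes, let $D(\va)$ be the distance from $\va$ to the nearest codeword of the class. Then $\Pr[D\le\beps b+2M]>\delta$. The lower tail in McDiarmid's inequality gives $\Ex D<\beps b+3M$, and the upper tail then gives $\Pr[D>\beps b+4M]\le\delta$. Since $\Lambda\delta<1$, some word is within distance $R$ of a codeword from each of the $\Lambda$ classes. This contradicts the choice of the code.

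The failure probability is therefore at most $(2\Lambda+1)\delta\le n^{-2}$, for $A$ large enough.
\end{proof}

\subsection{The game}

Given a good $\sigma$, we define a target game $\mathcal G_\sigma$. It has a group of $h$ players for each clock coordinate and a group of $b$ players for each register. Any remaining players have a constant target.

A pure strategy profile $\va$ determines a state $z(\va)$. If $\bar a_i$ is the fraction of the $i$th clock group that plays action $1$, then $y_i$ is $8(\bar a_i-\frac12)/\gamma$, truncated to $[-2,2]$. If the group of register $k$ plays the word $\va^{(k)}$, then
\[
\mu_{k,s}=\clip\Big(\frac1M\Big(\min_{s'\ne s}d(\va^{(k)},\vc_{s'})-d(\va^{(k)},\vc_s)\Big)\Big).
\]
At most one of these is positive for each $k$, as required.

Each command prescribes a string of actions to its group. The command $+$ prescribes action $1$ to all members, the command $-$ prescribes action $2$, and a symbol $s$ prescribes $\vc_s$. The target of player $i$ is the action prescribed to her by $\calR_\sigma(z(1,\va_{-i}))$. Here her own action is replaced by $1$, so the target depends only on the other players.

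\begin{lemma}\label{lem:game}
If $\vx$ is an $\eps$-obedient profile of $\mathcal G_\sigma$ and $\va\sim\vx$, then $z(\va)$ is stable with probability at least $1/2$.
\end{lemma}
\begin{proof}
Changing one action changes $Ky_i$ by at most $8K/(\gamma h)$, and changes the vector $(\mu_{k,s})_{s\in\Gamma}$ by at most $4/M$ in $\ell_1$-norm. Both bounds are at most $\eta/2$. Apply Lemma~\ref{lem:conc} to each of the $K+6\le n$ groups. For independent $\va,\va'\sim\vx$ we get
\[
\Pr\big[\|z(\va)-z(\va')\|>\eta/2\big]\le4n\cdot n^{-\eta^2A^2/256}\le n^{-2}.
\]
Call $\va$ \emph{central} if $\Pr_{\va'}[\|z(\va)-z(\va')\|>\eta/2]\le1/n$. By Markov's inequality, $\va$ is central with probability at least $1-1/n$.

Whether a group is locked to the string of some command depends only on $\vx$. If it is, each member plays her prescribed action with probability at least $1-\beps\ge\frac12+\frac\gamma2$. In that case $z(\va)$ obeys the command with probability at least $1-n^{-2}$. For a register this is Lemma~\ref{lem:code}. For a clock group, a failure requires $\bar a_i$ to deviate from its mean by $\gamma/4$ in the wrong direction, which has probability at most $\exp(-h\gamma^2/8)$.

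So with probability at least $1-2/n\ge1/2$, the profile $\va$ is central and $z(\va)$ obeys the commands of all locked groups. Fix such an $\va$, and consider a component whose command is constant within distance $\eta$ of $z(\va)$. With probability at least $1-1/n$ over $\va'$, all the states $z(1,\va'_{-i})$ lie within distance $\eta$ of $z(\va)$. The group of this component is therefore locked to that command, and $z(\va)$ obeys it. Hence $z(\va)$ is stable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
A payoff query to $\mathcal G_\sigma$ requires at most $n$ evaluations of the rule, and so at most $5n$ cell queries. Run the given algorithm, sample $\va$ from its output, and read the data registers of $z(\va)$. By Lemmas~\ref{lem:game} and~\ref{lem:stable}, for every good $\sigma$ this yields $v^*$ with probability at least $p/2$. Lemma~\ref{lem:search} gives
\[
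p/4\le8(5nq+1)\,m^{2-K}.
\]
Hence $p\le160n(q+1)m^{2-K}\le(q+1)m^{4-K}$. The proposition follows from \eqref{eq:rate} and $K\ge\kappa$.
\end{proof}

\section{A Reduction for Errors up to $1-1/\alpha$}\label{sec:filter}

For $\eps\ge1/2$, a group reveals only a short list of messages, and the commanded message is one of them. Following the idea of \cite{DLWZ}, we let each message describe several rounds, and in each round we discard the messages that disobey. The action sets in \cite{DLWZ} are large enough for one player to name a whole message. Here a group must agree on a codeword, and we arrange this by rounding to shifted grids.

\begin{proposition}\label{prop:filter}
For every constant $\eps\in(0,1-1/\alpha)$ there is $c>0$ such that the following holds for all large $n$. If an algorithm with $q$ payoff queries finds an $\eps$-obedient profile with probability at least $p$ in every $\alpha$-action, $n$-player target game, then $p\le(q+1)2^{-cn}$.
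\end{proposition}

In this section implicit constants may depend on $\eps$. We take $K=4$, so a state has ten components. Let $\Sigma=\{+,-\}^2\times\Gamma^8$ be the set of possible values of the rule, and let $\sigma$ be good.

\subsection{Tables}

A \emph{table} $F$ has a real entry $F_{k,s}$ for each component $k$ and each possible command $s$ for $k$. For each $k$, at most one entry exceeds $1/2$. A table determines a state $z(F)$ by
\[
\mu_{k,s}=\clip(8F_{k,s}-5),\qquad y_i=2\clip(8F_{i,+}-5)-2\clip(8F_{i,-}-5).
\]
Entries that are at most $5/8$ have no effect, and $z(F)$ obeys command $s$ for component $k$ whenever $F_{k,s}\ge3/4$. Also $\|z(F)-z(F')\|\le128\|F-F'\|_\infty$.

Write $\calR(F)=\calR_\sigma(z(F))$ and $\rho=\eta/128$. Let $D_{k,s}(F)$ be the $\ell_\infty$-distance from $F$ to the set of tables $F'$ with $\calR(F')_k\ne s$, and put
\[
\lambda_{k,s}(F)=\clip\big(2D_{k,s}(F)/\rho-1\big).
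\]
These functions are $(2/\rho)$-Lipschitz and have the following properties.
\begin{enumerate}
\item[(T1)] If $\lambda_{k,s}(F)>0$, then $\calR(F')_k=s$ for every table $F'$ within distance $\rho/2$ of $F$.
\item[(T2)] If $z(F)$ is not stable, then $\lambda_{k,s}(F)=1$ and $F_{k,s}<3/4$ for some $k$ and $s$.
\item[(T3)] The values of $\calR$ within distance $\rho$ of $F$, and hence all the numbers $\lambda_{k,s}(F)$, are determined by $O(1)$ cell queries.
\end{enumerate}
The first two follow from the definitions. For (T3), a symbol with positive strength at such a nearby table has $F_{k,s}>1/2$. This leaves at most one candidate for each register, and we apply (P3) to each of the five phases.

\subsection{The game}

Fix $\eps'$ with $\eps<\eps'<1-1/\alpha$, and let $I=I_\alpha(\eps')>0$. Set $\Lambda=\lceil4(\log\alpha)/I\rceil$, and choose a constant $T$ with $\Lambda(3/4)^T<1/2$. There are $J=20T$ groups of $b=\lfloor n/J\rfloor$ players. Any remaining players have a constant target.

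A \emph{message} is a sequence $\vw=(w_1,\dots,w_T)\in\Sigma^T$. Let $m=|\Gamma|$ be the largest integer with $(4m^8)^T\le2^{bI/2}$, so that $m=2^{\Omega(n)}$. Fix codewords $\vc(\vw)\in[\alpha]^b$ such that every ball of radius $\eps'b$ contains the codewords of fewer than $\Lambda$ messages. Random codewords fail to have this property with probability at most $\alpha^b2^{-\Lambda bI/2}<1$.

Given a pure strategy profile $\va$ in which group $h$ plays the word $\va^{(h)}$, define
\[
\nu_h(\vw)=\clip\left(\frac{\eps'b-d(\va^{(h)},\vc(\vw))}{(\eps'-\eps)b/2}\right),\qquad P_0(\vw)=\frac1J\sum_{h=1}^J\nu_h(\vw).
\]
Each $\nu_h$ has fewer than $\Lambda$ nonzero values, so the total mass $|P_0|$ is at most $\Lambda$. For $j=1,\dots,T$, define a table $F^j$ and a measure $P_j$ on messages by
\[
F^j_{k,s}=\frac{P_{j-1}(\{\vw:w_{j,k}=s\})}{\max\{|P_{j-1}|,1/4\}},\qquad
P_j(\vw)=P_{j-1}(\vw)\prod_{k}\Big(1-\max_{s\ne w_{j,k}}\lambda_{k,s}(F^j)\Big).
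\]
By induction on $j$, both $F^j$ and $P_j$ are $O(1)$-Lipschitz functions of $P_0$ in $\ell_1$-norm. Changing one action therefore changes $F(\va)=(F^1,\dots,F^T)$ by $O(1/n)$ in $\ell_1$-norm.

For $h\in[J]$, let $\lfloor\cdot\rfloor_h$ round every entry of a table down to the grid $\frac\rho2(\mathbb{Z}+h/J)$, and let
\[
\vw^h(\va)=\big(\calR(\lfloor F^1\rfloor_h),\dots,\calR(\lfloor F^T\rfloor_h)\big).
\]
The target of player $i$ in group $h$ is her entry of the codeword $\vc(\vw^h(1,\va_{-i}))$. By (T1), the messages $\vw^h(\va)$ never lose mass:
\begin{equation}\label{eq:survive}
P_T(\vw^h(\va))=P_0(\vw^h(\va))\qquad\text{for all }h\in[J].
\end{equation}

\begin{lemma}\label{lem:filter}
If $\vx$ is an $\eps$-obedient profile of this game and $\va\sim\vx$, then with probability at least $1/2$ one of the states $z(F^1),\dots,z(F^T)$ is stable.
\end{lemma}
\begin{proof}
Let $\delta=\rho/(8J)$. Call group $h$ \emph{safe} at $\va$ if no entry of $F(\va)$ that exceeds $1/2$ is within $\delta$ of the $h$th grid. There are at most $10T$ such entries, and each is within $\delta$ of at most one grid. So at least $J/2$ groups are safe. If $h$ is safe at $\va$ and $\|F(\va')-F(\va)\|_\infty\le\delta$, then $\vw^h(\va')=\vw^h(\va)$. Indeed, entries above $1/2$ keep their rounded values, and the other entries stay below $5/8$.

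By Lemma~\ref{lem:conc} and Markov's inequality, with probability $1-o(1)$ the profile $\va$ satisfies
\[
\Pr_{\va'\sim\vx}\big[\|F(\va')-F(\va)\|_\infty>\delta/2\big]\le1/n.
\]
Also with probability $1-o(1)$, every group that is locked to a string plays a word within distance $(\eps+\eps')b/2$ of it, by obedience and McDiarmid's inequality. Fix an $\va$ with both properties.

Resetting one action changes $F$ by less than $\delta/2$. So each safe group $h$ is locked to $\vc(\vw^h(\va))$, and hence $\nu_h(\vw^h(\va))=1$. By \eqref{eq:survive}, $|P_T|\ge1/2$. In particular, the denominator in the definition of each $F^j$ is $|P_{j-1}|$.

If $z(F^j)$ is not stable, take $k$ and $s$ from (T2). Round $j$ removes all messages with $w_{j,k}\ne s$, so $|P_j|\le\frac34|P_{j-1}|$. If this happened in every round, we would have $|P_T|\le\Lambda(3/4)^T<1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:filter}]
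By (T3), computing $F(\va)$ and all the messages $\vw^h(\va)$ takes $O(1)$ cell queries. A payoff query therefore takes $O(n)$ cell queries. Run the given algorithm, sample $\va$ from its output, choose $j\in[T]$ uniformly, and read the data registers of $z(F^j)$. By Lemmas~\ref{lem:filter} and~\ref{lem:stable}, for every good $\sigma$ this yields $v^*$ with probability at least $p/(2T)$. Lemma~\ref{lem:search} with $K=4$ gives $p=O(n(q+1)/m^2)$, and $m=2^{\Omega(n)}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:wsne}}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:actions}]
The upper bounds are Proposition~\ref{prop:upper}. By Lemma~\ref{lem:obey}, an algorithm for $\eps$-ANE finds $\eps$-obedient profiles. For constant $\eps<1/2$, apply Proposition~\ref{prop:lower}. There $\kappa=\Theta((n/\log n)^{1/3})$, so the loss in the exponent is $O(n/\kappa)=O(n^{2/3}\log^{1/3}n)$. The remaining lower bound in Theorem~\ref{thm:actions} is Proposition~\ref{prop:filter}, with the constant $c$ halved.
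\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Here $E=\Theta(\gamma^2n)$, where $\gamma=1/2-\eps$. No queries are needed when $\eps=1/2$. Otherwise Proposition~\ref{prop:upper} gives $2^{(1+o(1))E}$ queries when $E/\log n\to\infty$, and polynomially many when $E=O(\log n)$.

Suppose that $E/\log n\to\infty$. For the lower bound we may replace $\eps$ by $\max\{\eps,1/n\}$. This only makes the problem easier, and it changes $E$ by $O(\log n)$. In Proposition~\ref{prop:lower} we then have $\log(1/\eps)/\kappa\to0$. Indeed, this ratio is $O(n^{-1/3}\log^{4/3}n)$ when $\eps\le1/4$, and $O((E/\log n)^{-1/3})$ when $\eps>1/4$. So $2^{(1-o(1))E}$ queries are needed. If $E/\log n$ is merely unbounded, the same argument along a subsequence rules out a polynomial bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wsne}]
For large $n$, Lemma~\ref{lem:obey} shows that an $\eps$-WSNE of a target game is $0$-obedient, and hence $(1/n)$-obedient. Apply Proposition~\ref{prop:lower} with error $1/n$. Then $E=n\log\alpha-O(\log n)$, and the loss in the exponent is $O(n\log n/\kappa)=O(n^{2/3}\log^{4/3}n)$.
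\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convert}]
Run the algorithm of Proposition~\ref{prop:upper} and then the procedure. Together they find an $\eps$-WSNE with probability at least $4/9$, so by Theorem~\ref{thm:wsne} they make $2^{n-o(n)}$ queries. The first stage accounts for only $2^{(1-H(\eps'))n+o(n)}$ of these.
\end{proof}

\section{Conclusion}\label{sec:conclude}

In binary-action games, the randomized query exponent is $1-H(\eps)$ for $\eps$-ANE and $1$ for $\eps$-WSNE, throughout the nontrivial range of $\eps$. With $\alpha\ge3$ actions, the exponent for ANE is $I_\alpha(\eps)$ when $\eps<1/2$, and the complexity stays exponential up to $\eps=1-1/\alpha$.

The main remaining question is the exponent for $\alpha\ge3$ and $1/2\le\eps<1-1/\alpha$. The reduction of Section~\ref{sec:filter} stores several copies of a vertex and so does not reach $I_\alpha(\eps)$. We do not know whether this loss is necessary. It would also be interesting to find the second-order term in Theorem~\ref{thm:main}, where the upper bound has error $O(\sqrt{n\log n})$ and the lower bound has error $O(n^{2/3}\log^{1/3}n)$. Finally, does the same exponent govern the communication complexity of approximate Nash equilibria?

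\begin{thebibliography}{DFHM23}
\small

\bibitem[AW70]{AW}
R.~Ahlswede and J.~Wolfowitz.
The capacity of a channel with arbitrarily varying channel probability functions and binary output alphabet.
\emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 15, 1970.

\bibitem[Bab16]{Bab}
Y.~Babichenko.
Query complexity of approximate Nash equilibria.
\emph{Journal of the ACM} 63(4), 2016.

\bibitem[BR22]{BR}
Y.~Babichenko and A.~Rubinstein.
Communication complexity of approximate Nash equilibria.
\emph{Games and Economic Behavior} 134, 2022.

\bibitem[CCT17]{CCT}
X.~Chen, Y.~Cheng and B.~Tang.
Well-supported versus approximate Nash equilibria: query complexity of large games.
In \emph{ITCS}, 2017. arXiv:1511.00785.

\bibitem[CK81]{CK}
I.~Csisz\'ar and J.~K\"orner.
On the capacity of the arbitrarily varying channel for maximum probability of error.
\emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 57, 1981.

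\bibitem[DFHM23]{DFHM}
A.~Deligkas, J.~Fearnley, A.~Hollender and T.~Melissourgos.
Tight inapproximability for graphical games.
In \emph{AAAI}, 2023. arXiv:2209.15151.

\bibitem[DGHS23]{DGHS}
C.~Daskalakis, N.~Golowich, N.~Haghtalab and A.~Shetty.
Smooth Nash equilibria: algorithms and complexity.
arXiv:2309.12226, 2023.

\bibitem[DGP09]{DGP}
C.~Daskalakis, P.~W. Goldberg and C.~H. Papadimitriou.
The complexity of computing a Nash equilibrium.
\emph{SIAM Journal on Computing} 39(1), 2009.

\bibitem[DLWZ26]{DLWZ}
X.~Deng, N.~Li, Z.~Wang and J.~Zhang.
Hardness amplification for approximate Nash equilibrium with constantly many players.
arXiv:2610.25608, 2026.

\bibitem[GR18]{GR}
M.~G\"o\"os and A.~Rubinstein.
Near-optimal communication lower bounds for approximate Nash equilibria.
In \emph{FOCS}, 2018. arXiv:1805.06387.

\bibitem[GT17]{GT}
P.~W. Goldberg and S.~Turchetta.
Query complexity of approximate equilibria in anonymous games.
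\emph{Journal of Computer and System Sciences} 90, 2017.

\bibitem[HN18]{HN}
S.~Hart and N.~Nisan.
The query complexity of correlated equilibria.
\emph{Games and Economic Behavior} 108, 2018.

\bibitem[HPV89]{HPV}
M.~D. Hirsch, C.~H. Papadimitriou and S.~A. Vavasis.
Exponential lower bounds for finding Brouwer fixed points.
\emph{Journal of Complexity} 5(4), 1989.

\bibitem[McD89]{McD}
C.~McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem[Nas50]{Nash}
J.~Nash.
Equilibrium points in $n$-person games.
\emph{Proceedings of the National Academy of Sciences} 36(1), 1950.

\bibitem[PSW24]{PSW}
F.~Pernice, O.~Sprumont and M.~Wootters.
List-decoding capacity implies capacity on the $q$-ary symmetric channel.
arXiv:2410.20020, 2024.

\bibitem[Rub16]{Rub}
A.~Rubinstein.
Settling the complexity of computing approximate two-player Nash equilibria.
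In \emph{FOCS}, 2016. arXiv:1606.04550.

\end{thebibliography}

\end{document}
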